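# Shalika, linear and Galois periods of p-adic GL(n): a Robinson–Schensted criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the regular irreducible representations of a p-adic general linear group that have a Shalika, linear or Galois period. For an arbitrary irreducible representation we give a necessary condition and a sufficient condition for a Shalika or Galois period. Both are parity conditions on Robinson–Schensted shapes attached to the multisegment. Together they decide the question unless a part of the wrong parity is repeated.

## 1. Introduction

Let $F$ be a non-archimedean local field of characteristic $0$, and $\psi$ a nontrivial character of $F$. We consider three triples $(G_n,H_n,\Theta)$.

- **Shalika:** $G_n=GL_n(F)$, $H_{2m}=\{\left(\begin{smallmatrix}g&Y\\0&g\end{smallmatrix}\right)\}$ and $\Theta=\psi(\operatorname{tr}g^{-1}Y)$.
- **Linear:** $G_n=GL_n(F)$, $H_{2m}=G_m\times G_m$ and $\Theta=1$.
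- **Galois:** $G_n=GL_n(E)$ with $E/F$ quadratic, $H_n=GL_n(F)$ and $\Theta=1$.

A smooth complex representation $\pi$ is *distinguished* if $\operatorname{Hom}_{H_n}(\pi,\Theta)\neq0$. In the first two cases this requires $n$ to be even. Put $\pi^*=\pi^\vee$ in these cases and $\pi^*=\bar\pi^\vee$ in the Galois case. The basic problem is to determine the distinguished irreducible representations.

### Previous results

Matringe [M3] treated discrete series in the Shalika and linear cases and discussed when a linear period gives a Shalika period. The following classifications are now known:

- generic representations, in all three cases [M2, M5, M6];
- unitary representations, in the Galois [M4] and linear [Y] cases;
- ladder representations and products of mutually unlinked ladders, in the Galois case [Gu, GMM];
- Shalika periods for $GL_4$ [GT].

Gan [Ga] relates linear and Shalika periods by the theta correspondence. To my knowledge, complete classifications in arbitrary rank exist only for the different, much larger subgroup $GL_1\times GL_{n-1}$ (see [V, CH]).

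The difficulty is to decide whether a period on a standard module descends to its irreducible quotient. The expected criteria, that $\pi$ be self-dual or a functorial lift, fail in general [GMM].

### Statement of the results

Let $\nu=|\det|$. A cuspidal line stable under $*$, called *self-dual*, has the form $\Lambda=\{\rho\nu^x:x\in X\}$. Here $\rho\cong\rho^*$ is cuspidal and $X$ is $\mathbb Z$ or $\frac12+\mathbb Z$.

Choose the Langlands classification $L$ or the Zelevinsky classification $Z$. An irreducible $\pi$ then has a multisegment $\mathfrak m_\Lambda$ on each self-dual line, which is a multiset of segments $[a,b]$ with $a,b\in X$. Give the line a *type* by the following table.

| | $X=\mathbb Z$ | $X=\frac12+\mathbb Z$, for $L$ | $X=\frac12+\mathbb Z$, for $Z$ |
|---|---|---|---|
| $\rho$ distinguished | odd | even | odd |
| $\rho$ not distinguished | even | odd | even |

Put $c_0=0$ if $X=\mathbb Z$. Otherwise put $c_0=\frac12$ in even type and $c_0=-\frac12$ in odd type.

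A *ladder* is a sequence of segments with strictly increasing beginnings and strictly increasing ends. For $c\in X$, let $\mathfrak m_{(c)}$ consist of the segments $[a,b]$ of $\mathfrak m$ with $a\le -c$ and $b\ge c$. Define a partition $\lambda=\lambda^c(\mathfrak m)$ by
$$\lambda_1+\dots+\lambda_k=\text{the largest size of a union of $k$ disjoint ladders in }\mathfrak m_{(c)}.$$
Its parts are the column lengths of the RSK shape of $\mathfrak m_{(c)}$. Call a part *wrong* if its parity differs from the type of the line.

**Theorem A.** *Let $\pi$ be any irreducible representation, in the Shalika or Galois case.*

1. *If $\pi\cong\pi^*$ and no $\lambda^{c_0}(\mathfrak m_\Lambda)$ has a wrong part, then $\pi$ is distinguished.*
2. *If $\pi$ is distinguished, then $\pi\cong\pi^*$. Moreover, for every self-dual $\Lambda$ and every $c\ge c_0$, each wrong part of $\lambda^c(\mathfrak m_\Lambda)$ has even multiplicity.*

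Let $\Lambda_0$ be the line of characters $\nu^x$ of $GL_1(F)$, $x\in\frac12+\mathbb Z$. It has odd type for $L$.

**Theorem B.** *In the linear case, use $L$ and replace $c_0$ by $\frac12$ on $\Lambda_0$. Then A(2) holds. So does A(1), provided at most one segment of $\mathfrak m_{\Lambda_0}$ ends at $-\frac12$.*

Following [LM], call $\pi$ *regular* if no two of its segments have the same beginning or the same end. Let $\operatorname{ct}(\mathfrak m)$ be the number of *centred* segments $[-b,b]$ in $\mathfrak m$. Let $\operatorname{wd}(\mathfrak m)$ be the largest size of a subfamily totally ordered by inclusion.

**Theorem C.** *In all three cases, with the conventions above, a regular irreducible $\pi$ is distinguished if and only if $\pi\cong\pi^*$ and, on each self-dual line, $\mathfrak m=\mathfrak m_\Lambda$ satisfies*
$$\operatorname{ct}(\mathfrak m)=0\ \text{ in even type},\qquad \operatorname{wd}(\mathfrak m_{(c_0)})=\operatorname{ct}(\mathfrak m)\ \text{ in odd type}.$$

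Here are three consequences.

- For $w\in S_N$, the representation $L(\sum_j[-w(j),j])$ on the line $\nu^{\mathbb Z}$ has a Shalika model exactly when $w$ is a fixed-point-free involution. Only one of these representations is a ladder.
- A regular $L(\mathfrak m)$ with a linear period has a Shalika period exactly when $\operatorname{wd}((\mathfrak m_{\Lambda_0})_{(-1/2)})=\operatorname{ct}(\mathfrak m_{\Lambda_0})$. This settles the comparison discussed in [M3, §5] for regular representations.
- In the Galois case, let $\chi$ extend the quadratic character of $E/F$. Exactly one of $\rho$ and $\chi\rho$ is distinguished [Ka, AKT]. So if $\pi\cong\pi^*$ lies on one line and has no centred segment, then $\pi$ or $\chi\pi$ is distinguished. Jacquet's dichotomy, false in general, therefore holds for this whole class.

The proof shows that distinction passes to two-sided derivatives and can often be recovered from them. The main step is that it survives Knuth moves on fixed-point-free involutions. The possible obstructions are neighbours in the Kazhdan–Lusztig graph, and these have the wrong sign to be distinguished. Section 8 describes the case left open.

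## 2. Multisegments

Fix a self-dual line and one classification, written $\langle\mathfrak m\rangle$. Put $\rho_x=\rho\nu^x$ for $Z$ and $\rho_x=\rho\nu^{-x}$ for $L$. From now on $[a,b]$ means $\{\rho_a,\dots,\rho_b\}$, and $[b+1,b]$ is empty.

Put $[a,b]^*=[-b,-a]$, so that $\langle\mathfrak m\rangle^*=\langle\mathfrak m^*\rangle$. Call $\mathfrak m$ *symmetric* if $\mathfrak m=\mathfrak m^*$. Our change of sign for $L$ does not affect symmetric multisegments.

### 2.1. Standard modules

We use the following facts from [Z]. The nonzero maximal normalized Jacquet modules of $\langle a,b\rangle$ are the $\langle a,t\rangle\otimes\langle t+1,b\rangle$. Let $I(\mathfrak m)$ be the product of the $\langle\Delta\rangle$, $\Delta\in\mathfrak m$, in order of nondecreasing beginnings. Its unique irreducible quotient is $\langle\mathfrak m\rangle$.

The other constituents arise by repeatedly replacing two linked segments by their union and intersection. This creates no new beginnings or ends. For two linked segments, the kernel of $I(\Delta+\Delta')\to\langle\Delta+\Delta'\rangle$ is $\langle\Delta\cup\Delta'\rangle\times\langle\Delta\cap\Delta'\rangle$. If no segment of $\mathfrak m$ is linked to one of $\mathfrak n$, then $\langle\mathfrak m\rangle\times\langle\mathfrak n\rangle=\langle\mathfrak m+\mathfrak n\rangle$.

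Let $\mathfrak u(p,q)$ be the symmetric multisegment formed by $q$ consecutive translates of a segment of length $p$. By [T],
$$L\Big(\sum\mathfrak u(p_i,q_i)\Big)=\prod L(\mathfrak u(p_i,q_i))=Z\Big(\sum\mathfrak u(q_i,p_i)\Big).\tag{1}$$

### 2.2. Derivatives

These facts are from [J, Mi]. Write $\rho_x^k$ for the $k$-fold product of $\rho_x$. For irreducible $\pi$, let $k=\varepsilon^r_x(\pi)$ be maximal such that a Jacquet module of $\pi$ has a constituent $\tau\otimes\rho_x^k$. Then $\tau=D^r_x\pi$ is unique, $\varepsilon_x^r(\tau)=0$, and
$$\rho_x^k\times\tau\twoheadrightarrow\pi\hookrightarrow\tau\times\rho_x^k.$$
Moreover, $\pi$ is the only constituent of these products with $\varepsilon^r_x\ge k$. The left derivatives $\varepsilon^l_x,D^l_x$ have the mirror properties, and $(D^r_x\pi)^*=D^l_{-x}\pi^*$.

To compute $D^r_x\mathfrak m$, list the segments ending at $x-1$ or $x$ by increasing beginning. In a tie, put those ending at $x$ first. Write "(" for an end at $x-1$ and ")" for an end at $x$. Then $D^r_x$ lowers by one the ends given by unmatched ")". If $e_x$ is the number of ends at $x$, it follows that
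$$\varepsilon^r_x\ge e_x-e_{x-1}.\tag{2}$$

Put
$$D_x=D^l_{-x}D^r_x .$$
If there is no end at $x-1$ and no beginning at $1-x$, then $D_x$ lowers every end at $x$ and raises every beginning at $-x$. So applying all the $D_x$ in increasing order gives the *truncation* $[a,b]\mapsto[a+1,b-1]$, with segments of length at most two deleted.

### 2.3. RSK

RSK was applied to multisegments in [GL]. We need only its classical properties [Fu, BS].

Apply RSK to the pairs $(-a,b)$, $[a,b]\in\mathfrak m$. This gives a tableau $P$ of ends and a tableau $Q$ of negated beginnings. Strictly decreasing subwords are ladders, and weakly increasing subwords are nested families. By Greene's theorem the column lengths are as in §1, and there are $\operatorname{wd}(\mathfrak m)$ columns. The multisegment is symmetric if and only if $P=Q$, and it then has $\operatorname{ct}(\mathfrak m)$ odd columns.

The bracket rule is the usual crystal rule. Thus, if empty segments are formally retained, $D^r_x$ fixes $Q$ and applies to $P$ the maximal power of the crystal operator $x\mapsto x-1$. Likewise $D^l_{-x}$ fixes $P$ and acts on $Q$.

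**Lemma 2.1.** *Let $c\in X$ with $|c|\le\frac12$, and put $\lambda=\lambda^c(\mathfrak m)$. Applying operators $D_x$ with $x\ne c$ until none has any effect gives*
$$\sum_i\mathfrak u(\lambda_i+2c,\lambda_i).$$
*We call this the $c$-core. Its partition $\lambda^c$ is $\lambda$, except that parts equal to $1$ are lost when $c=-\frac12$.*

*Proof.* For $x<c$, the operator $D^r_x$ does not affect $\mathfrak m_{(c)}$. For $x>c$, the segments of $\mathfrak m_{(c)}$ form an initial part of the bracket word, so $D^r_x$ commutes with $\mathfrak m\mapsto\mathfrak m_{(c)}$. It therefore preserves $\lambda^c$, except when $c=-\frac12$ and an empty segment $[\frac12,-\frac12]$ is deleted. Such a segment lies in no ladder of size two in $\mathfrak m_{(c)}$, so deleting it removes a part $1$. The same holds for $D^l_{-x}$.

If the final multisegment is nonempty, its smallest end is $c$ and its largest beginning is $-c$. Both tableaux are killed by all crystal operators, so their $i$-th rows are filled with $c+i-1$. The multisegment is therefore determined by its shape, and the shape can be read from its ends.

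The displayed multisegment is also fixed by these $D_x$, since $[a,x]$ can be matched with $[a-1,x-1]$. Its ends give the required shape. ∎

**Corollary 2.2.** *Let $L(\mathfrak m)=Z(\mathfrak m')$ be self-dual. If $X=\mathbb Z$, then $\lambda^0(\mathfrak m)=\lambda^0(\mathfrak m')$. Otherwise, the parts greater than $1$ of $\lambda^{-1/2}$ for one classification are obtained by adding $1$ to the parts of $\lambda^{1/2}$ for the other.*

*Proof.* The operator $D_x$ for $L$ is $D_{-x}$ for $Z$. Compare the cores using (1). ∎

In particular, the conditions of Theorem A at $c=c_0$ do not depend on the classification.

## 3. Periods and induction

A distinguished representation of finite length has a distinguished irreducible constituent. We also use the following facts.

**(P1)** An irreducible distinguished $\pi$ satisfies $\pi\cong\pi^*$, and its period is unique up to a scalar. If it has a Shalika period, it has a linear period [Fl, JR].

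**(P2)** If $\pi_1$ and $\pi_2$ are distinguished, so is $\pi_1\times\pi_2$. See [M6, Theorem 1.1] for the Shalika case and [O, §7] for the others.

**(P3)** If $\pi$ is distinguished of finite length and $\sigma$ is irreducible, then $\sigma\times\pi\times\sigma^*$ is distinguished. For linear and Galois periods see [BD] and [O, §7]. We prove the Shalika case below.

**(P4)** In the Shalika and Galois cases, if a cuspidal $\rho$ is distinguished, then $St_2(\rho)=L([-\frac12,\frac12])$ is not. See [M3, Theorem 6.1] and [M1, AKT].

A *piece* of a Jacquet module means a successive quotient in a filtration by external tensor products. The next two statements hold for any choice of such filtrations.

**Lemma 3.1.** *In the Shalika or Galois case, suppose $\pi_1\times\pi_2$ is distinguished of finite length. Then, for some $b\ge0$, there are pieces $\alpha\otimes\beta$ of $r_{n_1-b,b}\pi_1$ and $\gamma\otimes\delta$ of $r_{b,n_2-b}\pi_2$ such that $\alpha$ and $\delta$ are distinguished and $\operatorname{Hom}(\gamma,\beta^*)\neq0$.*

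*Proof.* The Galois case is the geometric lemma of [M2, O].

In the Shalika case write $F^n=U\oplus U'$, where $H_n$ preserves $U$ and a prime denotes a second copy. The finitely many $H_n$-orbits of $n_1$-planes have representatives $W=W_0\oplus W_1'$ with $W_0,W_1\subset U$.

If $W_0\not\subset W_1$, choose $Y\in\operatorname{End}U$ with $YW_1=0$, $YU\subset W_0$ and $\psi(\operatorname{tr}Y)\ne1$. The corresponding element of $H_n$ acts trivially on $W$ and $F^n/W$. So this orbit supports no period.

Otherwise write $U=A\oplus B\oplus C$, with $W_0=A$ and $W_1=A\oplus B$, and let $a,b,c$ be the dimensions of the summands. The stabilizer $R$ of $W$ in $H_n$ lies in the parabolic $Q$ with successive blocks
$$A\oplus A',\quad B',\quad B,\quad C\oplus C'.$$
Its image in $GL(W)\times GL(F^n/W)$ is the semidirect product of $H_{2a}\times G_b^{\rm diag}\times H_{2c}$ with the full unipotent radical of type $(2a,b)\times(b,2c)$.

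Each of $\operatorname{Hom}(B,A)$, $\operatorname{Hom}(C,A)$ and $\operatorname{Hom}(C,B)$ occurs twice in the Lie algebra of $R$ and four times in that of $Q$. Hence $\delta_R=\delta_Q^{1/2}$ on $R$. By Frobenius reciprocity, the $\Theta$-coinvariants attached to this orbit are
$$(r_{2a,b}\pi_1\otimes r_{b,2c}\pi_2)_{H_{2a}\times G_b^{\rm diag}\times H_{2c},\ \Theta\otimes1\otimes\Theta}.\tag{3}$$
The lemma follows. ∎

**Corollary 3.2.** *Suppose $\rho_x\times\sigma$ is distinguished of finite length. Then either $x=0$ and $\sigma$ is distinguished, or a Jacquet module of $\sigma$ has a piece $\gamma\otimes\sigma'$ with $\gamma\twoheadrightarrow\rho_{-x}$ and $\sigma'$ distinguished. The mirror statement holds for $\sigma\times\rho_{-x}$.*

*This holds in the Shalika and Galois cases. It also holds in the linear case for $L$ on $\Lambda_0$, provided $x\ne\frac12$.*

*Proof.* Only the linear case remains, where $\rho_x=\nu^{-x}$. There are three $H_{2m}$-orbits on $\mathbb P^{2m-1}$.

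At either closed orbit, a scalar $t$ on the line acts on the fibre by $|t|^{-x+m-1/2}$, while the stabilizer has modulus $|t|^{m-1}$. These orbits contribute only if $x=\frac12$.

At the open orbit, the stabilizer has Levi factor $\{(t,t,g_1,g_2)\}$ with $g_i\in G_{m-1}$. Its modulus is $|t|^{2m-2}|\det g_1g_2|^{-1}$, which is $\delta_Q^{1/2}$ for $Q$ of type $(1,1,2m-2)$. Its unipotent radical maps onto the unipotent radical of type $(1,2m-2)$ in $G_{2m-1}$. Frobenius reciprocity gives the assertion. Applying $g\mapsto{}^tg^{-1}$ gives its mirror. ∎

The next lemma is a smooth version of the unfolding used in [M3, §5]; compare [Ga].

**Lemma 3.3.** *Let $\pi$ be an irreducible representation of $GL_{2m}(F)$, with $L$-multisegment $\mathfrak m$ on $\Lambda_0$.*

(a) *If $e_{-1/2}(\mathfrak m)=0$ and $\pi$ has a linear period, then it has a Shalika period.*

(b) *Suppose $\pi$ is self-dual, $e_{-1/2}(\mathfrak m)=1$ and $e_{-3/2}(\mathfrak m)=0$. If $D_{-1/2}\pi$ has a Shalika period, then $\pi$ has a linear period.*

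*Proof.* Put $H=G_m\times G_m$, and let $N\cong M_m(F)$ be the unipotent radical of type $(m,m)$. View $\pi$ as the compactly supported sections of an $H$-equivariant sheaf on $\widehat N$ [BZ]. Let $V_l$ be the subquotient given by the orbit of corank $l$, and put $p=m-l$.

The stabilizer $R\subset H$ of a point in this orbit has Levi factor $\{(g_1,g,g,g_2)\}\cong G_l\times G_p\times G_l$, and $\delta_R=|\det g_1/\det g_2|^{p}$. The group $RN$ contains the unipotent radical of the parabolic $Q$ of type $(l,2p,l)$, for which $\delta_Q^{1/2}=|\det g_1/\det g_2|^{p+l/2}$. Shapiro's lemma for smooth homology [BD] gives
$$H_i(H,V_l)=H_i\big(G_l\times G_p\times G_l,\ (r_Q\pi)_{\psi}\otimes(\nu^{l/2}\otimes1\otimes\nu^{-l/2})\big).\tag{4}$$
Here the subscript $\psi$ denotes the exact functor of twisted coinvariants for the unipotent radical of the middle Shalika group.

Let $\alpha\otimes\beta\otimes\gamma$ be a constituent of $r_Q\pi$. Then $\gamma$ is a constituent of a product of final parts of segments of $\pi$. The multisegment of $\nu^{l/2}$ consists of the singletons $-\frac12,\dots,\frac12-l$. So $\gamma=\nu^{l/2}$ forces all these points to be ends of $\mathfrak m$. For self-dual $\pi$, so does $\alpha=\nu^{-l/2}$.

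In (a), it follows that $H_0(H,V_l)=0$ for $l\ge1$. Thus $H_0(H,V_0)\ne0$, and this is the space of Shalika coinvariants.

In (b), for $l\ge2$ both outer factors of every constituent have zero coinvariants in (4). The Künneth formula gives $H_1(H,V_l)=0$. Hence $H_0(H,V_1)$ injects into $H_0(H,\pi/V_0)$. It is nonzero because $r_{1,2m-2,1}\pi$ has the quotient $\nu^{-1/2}\otimes D_{-1/2}\pi\otimes\nu^{1/2}$. ∎

*Proof of (P3) in the Shalika case.* For $s$ outside a countable set, $\sigma\nu^s\times\sigma^\vee\nu^{-s}$ is irreducible and has no support on $\Lambda_0$. It has a linear period, hence a Shalika period by Lemma 3.3(a). Outside a further countable set, $\sigma\nu^s$ commutes with $\pi$. By (P2), $\sigma\nu^s\times\pi\times\sigma^\vee\nu^{-s}$ is then distinguished.

Put $\mathcal B=\mathbb C[T^{\pm1}]$ and $\xi=T^{\operatorname{val}\det}$. The Shalika coinvariants of the $\mathcal B$-family $\sigma\xi\times\pi\times\sigma^\vee\xi^{-1}$ have infinitely many nonzero fibres. If they are finitely generated over $\mathcal B$, every fibre is nonzero, and we are done.

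We prove finite generation for all products $\sigma_1\xi^{k_1}\times\dots\times\sigma_r\xi^{k_r}$ with $\sigma_i$ of finite length, by induction on $r$. For $r=1$ and $k_1=0$, use uniqueness in (P1). For $r=1$ and $k_1\ne0$, the action of the centre shows that a nonzero polynomial kills the coinvariants. They are therefore the coinvariants of a representation of finite length, and (P1) applies again.

For $r>1$, split off the first factor and use (3), which is valid for families. After filtering the Jacquet modules, the outer coinvariants are finitely generated by induction. The middle ones have the form $(\beta\xi^{k_1}\otimes_{\mathcal B}\gamma)_{G_b}$, with $\beta$ irreducible and $\gamma$ an admissible $\mathcal B$-family. If a compact open subgroup $K$ fixes a nonzero vector of $\beta$, this module is a quotient of $\gamma^K$. So it is finitely generated. ∎

**Lemma 3.4.** *Consider the Shalika or Galois case. Let $\mathfrak m$ be symmetric with all ends nonnegative, and obtain $\mathfrak m^-$ by $[a,b]\mapsto[a+\frac12,b-\frac12]$. If $Z(\mathfrak m)$ is distinguished, so is $Z(\mathfrak m^-)$.*

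*Proof.* Assume $\mathfrak m\neq0$ and put $\pi=Z(\mathfrak m)$. We first show that some shifted Bernstein–Zelevinsky derivative $\nu^{1/2}\pi^{(k)}$, $k\ge1$, is distinguished. In the Galois case this follows from the mirabolic filtration and [Ka, Proposition 1].

In the Shalika case we follow the mirabolic method of [M3, CM]. Let $\tau$ be a representation of the mirabolic group $P_{2m}$ with a nonzero $(H_{2m}\cap P_{2m},\Theta)$-functional. It suffices to show that either $\nu^{1/2}\Psi^-\Phi^-\tau$ is distinguished, or $m>1$ and $(\Phi^-)^2\tau$ has such a functional for $m-1$.

Let $v_1,\dots,v_{2m}$ be the standard basis. View $\tau$ as a sheaf on the dual of the unipotent radical of $P_{2m}$. The functional is supported on the covectors agreeing with $v_m^*$ on $v_1,\dots,v_m$. These form one orbit. Move $v_m$ to the last position among $v_1,\dots,v_{2m-1}$. The stalk at $v_m^*$ is then $\nu^{1/2}\Phi^-\tau$, and the stabilizer has image
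$$\left\{\begin{pmatrix}g&Y&u\\0&g&0\\0&0&1\end{pmatrix}:g\in G_{m-1}\right\}\subset P_{2m-1}.$$
The ratio of modulus characters in Frobenius reciprocity is $|\det g|=\nu^{1/2}$. We obtain a functional on $\Phi^-\tau$ transforming under this group by $\psi(\operatorname{tr}g^{-1}Y)$.

Now view $\Phi^-\tau$ as a sheaf. Invariance under $u$ confines the functional to covectors $(0,\eta)$. The orbit $\eta=0$ gives the first alternative. On the orbit $\eta\ne0$, the stalk is $\nu^{1/2}(\Phi^-)^2\tau$, the stabilizer is given by $g\in P_{m-1}$, and the modulus ratio is again $|\det g|$. This gives the second alternative.

Finally, the derivatives of $I(\mathfrak m)$ are filtered by products in which some segments lose their last point. By symmetry, the total length of $\mathfrak m$ is $\sum(2b+1)$. After twisting by $\nu^{1/2}$, the sum of the cuspidal exponents is therefore $\sum(b+\frac12)$, taken over the segments not shortened. Distinction forces this sum to vanish, so every segment is shortened. Thus $\pi^{(k)}$ is the highest derivative, and $\nu^{1/2}\pi^{(k)}=Z(\mathfrak m^-)$ by [Z, Theorem 8.1]. ∎

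## 4. Descent, ascent and necessity

Lemmas 4.1 and 4.2 hold in every case covered by Corollary 3.2.

**Lemma 4.1 (descent).** *If $\pi$ is irreducible and distinguished, so is $D_x\pi$.*

*Proof.* Put $\pi'=D_x\pi$. Then $\varepsilon^r_x(\pi')=\varepsilon^l_{-x}(\pi')=0$, and $\pi$ is a quotient of some $\rho_x^k\times\pi'\times\rho_{-x}^l$. This product is distinguished.

If $k>0$, apply Corollary 3.2 to its first factor, using the usual filtration of the Jacquet module of a product. The factor $\rho_{-x}$ cannot come from $\pi'$. So a product of the same form with smaller $k+l$ is distinguished. If $k=0<l$, use the mirror statement. Induction finishes the proof. ∎

**Lemma 4.2 (ascent).** *Let $\pi=\langle\mathfrak m\rangle$ with $\mathfrak m$ symmetric. Let $x\ne0$ and $k=\varepsilon_x^r(\pi)$. Suppose $D_x\pi$ is distinguished.*

(a) *The product $\rho_x^k\times D^r_x\pi$ is distinguished.*

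(b) *Suppose also that $x\neq\frac12$, that $e_{-x}(\mathfrak m)=e_{-x-1}(\mathfrak m)=0$, and that $k=e_x(\mathfrak m)-e_{x-1}(\mathfrak m)$. Then $\pi$ is distinguished.*

*Proof.* (a) Put $\tau=D^r_x\pi$. Since $\rho_x\ne\rho_{-x}$, we have $\varepsilon^l_{-x}(\tau)=\varepsilon^l_{-x}(\pi)=k$.

By (P3), $\rho_x^k\times D_x\pi\times\rho_{-x}^k$ is distinguished. So $\rho_x^k\times\sigma$ is distinguished for some constituent $\sigma$ of $D_x\pi\times\rho_{-x}^k$. Applying Corollary 3.2 $k$ times gives $\varepsilon^l_{-x}(\sigma)\ge k$. By §2.2, $\sigma=\tau$.

(b) Let $\langle\mathfrak n\rangle$ be a distinguished constituent of $\rho_x^k\times\tau$. Each end of $\mathfrak n$ is an end of $\mathfrak m$ or equals $x-1$. Hence $\mathfrak n$ has no end at $-x$ or $-x-1$. By symmetry, neither $\mathfrak m$ nor $\mathfrak n$ has a beginning at $x$ or $x+1$.

The cuspidal support determines the number of ends at $y$ minus the number of beginnings at $y+1$. So $\mathfrak m$ and $\mathfrak n$ have the same $e_x$ and $e_{x-1}$. By (2), $\varepsilon^r_x(\langle\mathfrak n\rangle)\ge k$. Thus $\mathfrak n=\mathfrak m$. ∎

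Until §7 we work in the Shalika or Galois case, unless stated otherwise. By descent, truncation preserves distinction.

**Lemma 4.3.** *In even type, if $I(\mathfrak m)$ is distinguished, then $\mathfrak m=\mathfrak n+\mathfrak n^*$ for some $\mathfrak n$.*

For Galois periods and $L$ this is due to Gurevich [Gu].

*Proof.* No nonempty segment gives a distinguished representation. Indeed, it would be centred by (P1). Truncation would then make $\rho$ or $\langle-\frac12,\frac12\rangle$ distinguished, contrary to the definition of even type, (P4) or Lemma 3.4.

Write $I(\mathfrak m)=\langle a,b\rangle\times\sigma$, where $a$ is the smallest point of the support. The support is symmetric, so its largest point is $-a$. In Lemma 3.1, $\alpha$ must be empty and $\beta=\langle a,b\rangle$.

We may take $\gamma$ to be a product of initial parts of the other segments. It is a standard module with quotient $\langle-b,-a\rangle$, so just one initial part is nonempty, namely $[-b,-a]$. This is a whole segment because $-a$ is maximal. Thus $\delta=I(\mathfrak m-[a,b]-[a,b]^*)$ is distinguished, and induction applies. ∎

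**Proof of Theorem A(2).** Write $\pi$ as the product of its components on the cuspidal lines. Split off the component on a self-dual line. Only $b=0$ can occur in Lemma 3.1, so that component is distinguished. We may therefore assume $\pi=\langle\mathfrak m\rangle$ lies on one line.

Truncation replaces $\lambda^c$ by $\lambda^{c+1}$, apart from parts equal to $1$ when $c=-\frac12$. Those parts are not wrong. So it suffices to treat $c=c_0$. Put $\lambda=\lambda^{c_0}(\mathfrak m)$. The $c_0$-core is distinguished by descent.

In even type, the core has one centred segment of length $\lambda_i+2c_0$ for each odd $\lambda_i$, and no others. Lemma 4.3 gives the assertion. Corollary 2.2 then gives it in odd type when $X=\frac12+\mathbb Z$.

In odd type with $X=\mathbb Z$, the core is $Z(\sum\mathfrak u(\lambda_i,\lambda_i))$. By Lemma 3.4, $Z(\sum\mathfrak u(\lambda_i-1,\lambda_i))$ is distinguished. It lies on a half-integral line of odd type, and its partition $\lambda^{-1/2}$ consists of the $\lambda_i>1$. The previous case applies. ∎

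## 5. Sufficiency in even type

By (P2) and (P3), Theorem A(1) also reduces to one self-dual line. In even type, §2.3 shows that it is the following statement.

**Theorem 5.1.** *In even type, $\langle\mathfrak m\rangle$ is distinguished whenever $\mathfrak m$ is symmetric and has no centred segment.*

Fix $x_0\in X$ with $x_0\ge1$, and put $x_i=x_0+i$. For $w\in S_N$ define
$$\mathfrak m_w=\sum_{i=1}^N[-x_{w(i)},x_i],\qquad\pi_w=\langle\mathfrak m_w\rangle.$$
By Lemma 4.3, if $I(\mathfrak m_w)$ or $\pi_w$ is distinguished, then $w$ is a fixed-point-free involution. All such involutions in $S_N$ have the same sign. Note also that $\varepsilon^r_{x_{j+1}}(\pi_w)$ is $1$ if $w(j)<w(j+1)$ and $0$ otherwise.

### 5.1. A parity lemma

In the group ring of a symmetric group put
$$C_z=\sum_{y\le z}\operatorname{sgn}(yz)P_{y,z}(1)\,y,$$
where $P_{y,z}$ is the Kazhdan–Lusztig polynomial. For a simple reflection $s$ we have $C_s=s-1$. By [KL, §2.3], $C_zs=-C_z$ if $zs<z$, and
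$$C_zC_s=C_{zs}+\sum_{y<z,\ ys<y}\mu(y,z)C_y\qquad\text{if }zs>z.\tag{5}$$
The coefficient $\mu(y,z)$ vanishes unless $y$ and $z$ have opposite signs. If $y<z$, $zs<z$ and $ys>y$, it also vanishes unless $y=zs$.

We use the Kazhdan–Lusztig character formula in the form of [LM, §10]. Take $a_0>\dots>a_N$ and $b_0\le\dots\le b_N$ in $X$. Define a linear map from the group ring of permutations of $\{0,\dots,N\}$ to the Grothendieck ring by
$$\Phi(z)=\prod_i\langle a_{z(i)},b_i\rangle.$$
Here $\langle b+1,b\rangle=1$, and $\langle a,b\rangle=0$ for $a>b+1$. Suppose $\Phi(z)\ne0$, and $z(i)<z(i+1)$ whenever $b_i=b_{i+1}$. Then
$$\Phi(C_z)=\Big\langle\sum_i[a_{z(i)},b_i]\Big\rangle.\tag{6}$$
The formula for $L$ follows from that for $Z$ by the Zelevinsky involution and duality.

**Lemma 5.2.** *Suppose $w(j)<w(j+1)$, and put $x=x_{j+1}$. Every self-dual constituent of $\rho_x\times D^r_x\pi_w$ is either $\pi_w$ or some $\pi_y$ with $\operatorname{sgn}y=-\operatorname{sgn}w$.*

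*Proof.* Take
$$(a_i)=(x,-x_1,\dots,-x_N),\qquad(b_i)=(x_1,\dots,x_j,x_j,x_{j+1},\dots,x_N).$$
Put $s=(j-1\ \ j)$ and $t=(j\ \ j+1)$. For $y\in S_N$ put
$$\iota(y)=(y(1),\dots,y(j-1),0,y(j),\dots,y(N)).$$
Then $\Phi(\iota(y))=I(\mathfrak m_y)$ and $\Phi(C_{\iota(y)})=\pi_y$. Also $\Phi(hs)=\Phi(h)$ for all $h$, so $\Phi(C_z)=0$ when $zs<z$.

Let $J$ be the span of the $z$ with $z^{-1}(0)<j-1$. These form a lower set in the Bruhat order. The space $J$ is killed by $\Phi$ and is stable under right multiplication by $s$ and $t$.

Put $u=\iota(w)$. Every $z\le ut$ lies in $J$ or has the form $\iota(y)$. The product $\Phi(\iota(y)st)$ is obtained from $\Phi(\iota(y))$ by lowering the end $x$ and multiplying by $\rho_x$. Lowering this end computes the coefficient of $\rho_x$ on the right in the Jacquet module. Hence $\Phi(C_ust)=\rho_x\times D_x^r\pi_w$ in the Grothendieck ring. Expanding $s=1+C_s$ and $t=1+C_t$ gives
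$$\rho_x\times D_x^r\pi_w=\pi_w+\Phi(C_uC_t)+\Phi(C_uC_sC_t).$$

By (5), the middle term is a sum of $\pi_y$ with $\operatorname{sgn}y=-\operatorname{sgn}w$.

Since $\iota(y)s>\iota(y)$ for every $y$, formula (5) gives $C_uC_s\equiv C_{us}$ modulo $J$. Expand $C_{us}C_t$ by (5). A lower term $C_z$ with $zs<z$ is killed by $\Phi$. A lower term with $zs>z$ would have $z=u$, which is impossible because $ut>u$. So the last term is $\Phi(C_{ust})$.

By (6), this is irreducible. Its multisegment contains $[x,x]$ and has only positive ends, so it is not self-dual. ∎

### 5.2. Fixed-point-free involutions

**Proposition 5.3.** *In even type, $\pi_w$ is distinguished for every fixed-point-free involution $w$.*

*Proof.* Under RSK, these involutions correspond to the standard tableaux with only even columns.

*Step 1: one column.* We follow the ladder argument of [Gu]. Let $w_0$ be the longest element of $S_N$, with $N$ even. Write $I(\mathfrak m_{w_0})=\langle\Delta_1\rangle\times\dots\times\langle\Delta_N\rangle$. Since $\Delta_{N+1-i}=\Delta_i^*$, it is distinguished by (P3).

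For each $j$, the union and intersection of $\Delta_j$ and $\Delta_{j+1}$ give a submodule $I(\mathfrak m_{w_0s_j})$. It is not distinguished, because $w_0s_j$ has the wrong sign. So the quotient by the sum of these submodules has a distinguished constituent $\pi_y$.

For every $j$, this $\pi_y$ is a constituent of
$$\langle\Delta_1\rangle\times\dots\times\langle\Delta_j+\Delta_{j+1}\rangle\times\dots\times\langle\Delta_N\rangle.$$
Every factor has $\varepsilon^r_{x_{j+1}}=0$. Hence $y(j)>y(j+1)$ for all $j$, and $y=w_0$.

*Step 2: one tableau of each shape.* Let $w$ reverse consecutive blocks of even sizes $\lambda_1,\lambda_2,\dots$. Its tableau has column lengths $\lambda_i$. Segments from different blocks are nested, so $\pi_w$ is a product of representations from Step 1. It is distinguished by (P2).

*Step 3: Knuth moves.* Standard tableaux of one shape are connected by elementary dual Knuth moves. Such a move involves three consecutive letters, which we rename $1,2,3$. It changes their order in a reading word by $132\leftrightarrow231$ or $312\leftrightarrow213$. Crystal operators commute with insertion and give
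$$132\to131\to121\leftarrow221\leftarrow231,$$
$$312\to311\to211\leftarrow212\leftarrow213.$$
By §2.3, each arrow is an operator $D_x$ on symmetric multisegments, with $\varepsilon^r_x=1$.

Distinction passes along every arrow by Lemma 4.1. The sources of the inner arrows have $e_x-e_{x-1}=1$, so it passes backwards along these by Lemma 4.2(b).

The source of an outer arrow is some $\pi_w$ with $w$ a fixed-point-free involution. Suppose $D_x\pi_w$ is distinguished. By Lemma 4.2(a), $\rho_x\times D^r_x\pi_w$ has a distinguished constituent. By Lemma 5.2, it is $\pi_w$ or a $\pi_y$ of the opposite sign. The latter is impossible by Lemma 4.3. So distinction passes backwards along the outer arrows too.

Distinction is therefore constant on the tableaux of a given shape, and Step 2 finishes the proof. ∎

### 5.3. Proof of Theorem 5.1

We obtain $\mathfrak m$ from some $\mathfrak m_w$ by operators $D_x$. This is a self-dual form of the symmetrization procedure of [D]. Every change of an end below is accompanied by the dual change of a beginning.

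First lengthen all segments equally on both sides until all ends are at least $2$. Truncation recovers $\mathfrak m$.

Suppose an end $x$ is repeated. Raise all ends greater than $x$ by one. The operators $D_{x+2},D_{x+3},\dots$ undo this. Now take a longest segment $[a,x]$ ending at $x$. It differs from its dual, so we may replace
$$[a,x]+[-x,-a]\quad\text{by}\quad[a,x+1]+[-x-1,-a].$$
The result is symmetric, has no centred segment, and has more distinct ends. By the choice of $a$, the new end is unmatched, and so is the new beginning. Thus $D_{x+1}$ undoes the change.

We reach a multisegment with distinct ends $b_1<\dots<b_N$. It has the form $\sum[-b_{w(i)},b_i]$ for a fixed-point-free involution $w$. Take $x_0$ large. Starting from $\mathfrak m_w$, lower $x_1$ to $b_1$, then $x_2$ to $b_2$, and so on. Each unit step is an operator $D_x$. Proposition 5.3 and Lemma 4.1 complete the proof. ∎

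## 6. Sufficiency in odd type

For $X=\frac12+\mathbb Z$, Theorem A(1) in odd type follows from Theorem 5.1 and Corollary 2.2. The integral case needs one more construction.

Let $\mathfrak m$ be symmetric and $C$ a sufficiently large integer. Obtain $\mathfrak m'$ by adding $C$ to every nonnegative end and subtracting $C$ from every nonpositive beginning. For $y\in X$ with $y\le0$, obtain $\mathfrak m'_y$ from $\mathfrak m'$ by lowering every end $b<y$ by one and raising every beginning $a>-y$ by one.

**Lemma 6.1.** *If $\langle\mathfrak m'_y\rangle$ is distinguished, so is $\langle\mathfrak m\rangle$. This also holds in the linear case for $L$ on $\Lambda_0$.*

*Proof.* For $x\le-1$ we have $e_{x-1}(\mathfrak m'_x)=0$ and $D_x\mathfrak m'_x=\mathfrak m'_{x+1}$. Whenever this operation is nontrivial, $-x$ and $-x-1$ lie in $[0,C)$, where there are no ends. So Lemma 4.2(b) applies successively at $x=y-1,y-2,\dots$, and $\langle\mathfrak m'\rangle$ is distinguished.

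We pass from $\mathfrak m'$ to $\mathfrak m$ by lowering the positive ends in increasing order, $C$ times. This uses only operators $D_x$ with $x\ge1$, so Lemma 4.1 applies. ∎

Now let $X=\mathbb Z$, let $\rho$ be distinguished, and suppose $\lambda^0(\mathfrak m)$ has only odd parts. By Corollary 2.2 we may use $Z$. Put $\mathfrak n=\mathfrak m'_0$. It has the same partition $\lambda^0$ as $\mathfrak m$, and no end at $-1$ or $0$.

Let $K$ be at least the number of segments of $\mathfrak n$, and put $\mathfrak p=\mathfrak n+K[0,0]$. A largest nested family in $\mathfrak p$ can be chosen to contain all copies of $[0,0]$. Therefore
$$\operatorname{wd}(\mathfrak p)=K+\operatorname{wd}(\mathfrak n_{(0)})=K+\operatorname{ct}(\mathfrak n)=\operatorname{ct}(\mathfrak p).$$
So every column of the RSK shape of the whole multisegment $\mathfrak p$ is odd.

Lengthen every segment of $\mathfrak p$ on both sides by the same large element of $\frac12+\mathbb Z$. The result has positive ends and the same shape. It lies on a half-integral line of odd type, so it is distinguished by the case already proved.

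Lemma 3.4, followed by truncation, shows that $Z(\mathfrak p)$ is distinguished. Since $D_0\mathfrak p=\mathfrak n$, so is $Z(\mathfrak n)$. Lemma 6.1 now completes the proof of Theorem A. ∎

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** By (P1) and Lemma 3.3(a), a cuspidal representation has a linear period if and only if it has a Shalika period. So the types agree in the two cases.

Suppose $\pi$ has a linear period. On $\Lambda_0$, apply the $D_x$ with $x<0$ in increasing order. The result has a linear period and no end at $-\frac12$, so it has a Shalika period by Lemma 3.3(a). These operations change neither $(\mathfrak m_{\Lambda_0})_{(1/2)}$ nor the other lines. Theorem A(2) gives the necessary conditions.

For sufficiency, the product of the components outside $\Lambda_0$ has a Shalika period by Theorem A, hence a linear period. By (P2), it remains to treat $\mathfrak m=\mathfrak m_{\Lambda_0}$. If $e_{-1/2}(\mathfrak m)=0$, then $\mathfrak m_{(-1/2)}=\mathfrak m_{(1/2)}$ and Theorem A applies.

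Otherwise put $\mathfrak n=\mathfrak m'_{-1/2}$. It has one end at $-\frac12$ and none at $-\frac32$. Also
$$\lambda^{-1/2}(D_{-1/2}\mathfrak n)=\lambda^{1/2}(\mathfrak m).$$
So $D_{-1/2}\langle\mathfrak n\rangle$ has a Shalika period by Theorem A. By Lemma 3.3(b), $\langle\mathfrak n\rangle$ has a linear period. By Lemma 6.1, so does $\langle\mathfrak m\rangle$. ∎

**Proof of Theorem C.** For symmetric $\mathfrak m$, let $d_c$ be the number of wrong parts of $\lambda^c(\mathfrak m)$. By §2.3,
$$d_c=\operatorname{ct}(\mathfrak m_{(c)})\ \text{ in even type},\qquad d_c=\operatorname{wd}(\mathfrak m_{(c)})-\operatorname{ct}(\mathfrak m_{(c)})\ \text{ in odd type}.$$
The stated condition is $d_{c_0}=0$. It is sufficient by Theorems A and B.

Conversely, distinction makes every $d_c$ with $c\ge c_0$ even. By regularity, $\mathfrak m_{(c)}$ is obtained from $\mathfrak m_{(c+1)}$ by adding one of the following:

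- nothing;
- the segment $[-c,c]$, which is contained in all the others;
- a pair $[a,c]$, $[-c,-a]$ that is not nested.

In each case $d_c-d_{c+1}\in\{0,1\}$. Since $d_c=0$ for large $c$, all these $d_c$ vanish. ∎

## 8. What remains open

Theorem A does not classify all distinguished representations. It leaves the case where wrong parts occur and all have even multiplicity. The partitions $\lambda^c$ alone cannot decide that case.

To see this, take $X=\mathbb Z$ in odd type, and put
$$\mathfrak m_1=2[-1,0]+2[0,1],\qquad\mathfrak m_2=[-1,0]+[0,1]+[-2,0]+[0,2].$$
Both have $\lambda^0=(2,2)$, and $\lambda^c$ is empty for $c\ge1$. The representation $\langle\mathfrak m_1\rangle$ is distinguished by (1) and (P3).

On the other hand, $\mathfrak m_2=D_1\mathfrak n$ for $\mathfrak n=[-1,0]+[0,1]+[-2,1]+[-1,2]$. Since $\lambda^1(\mathfrak n)=(2)$, the representation $\langle\mathfrak n\rangle$ is not distinguished. By Lemma 4.2(b), neither is $\langle\mathfrak m_2\rangle$.

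I also do not know whether the extra hypothesis in Theorem B can be removed. It holds automatically for regular representations.

## References

[AKT] U. K. Anandavardhanan, A. Kable, R. Tandon, *Distinguished representations and poles of twisted tensor L-functions*, Proc. AMS 132 (2004).

[BD] P. Blanc, P. Delorme, *Vecteurs distributions H-invariants de représentations induites, pour un espace symétrique réductif p-adique G/H*, Ann. Inst. Fourier 58 (2008).

[BS] D. Bump, A. Schilling, *Crystal Bases*, World Scientific, 2017.

[BZ] I. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F), where F is a non-archimedean local field*, Russian Math. Surveys 31 (1976).

[CH] Q. Chen, J. Huang, *Classification of GL₁(D)×GLₙ₋₁(D)-distinguished representations*, arXiv:2611.19149.

[CM] J. Cogdell, N. Matringe, *The functional equation of the Jacquet–Shalika integral representation of the local exterior-square L-function*, Math. Res. Lett. 22 (2015).

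[D] T. Deng, *Symmetrization of representations of GL_N*, arXiv:1905.05609.

[Fl] Y. Flicker, *On distinguished representations*, J. reine angew. Math. 418 (1991).

[Fu] W. Fulton, *Young Tableaux*, Cambridge University Press, 1997.

[Ga] W. T. Gan, *Periods and theta correspondence*, Proc. Sympos. Pure Math. 101 (2019).

[GL] M. Gurevich, E. Lapid, *Robinson–Schensted–Knuth correspondence in the representation theory of the general linear group over a non-archimedean local field*, arXiv:1902.09180.

[GMM] M. Gurevich, J.-J. Ma, A. Mitra, *On two questions concerning representations distinguished by the Galois involution*, arXiv:1609.03155.

[GT] W. T. Gan, S. Takeda, *On Shalika periods and a theorem of Jacquet–Martin*, Amer. J. Math. 132 (2010).

[Gu] M. Gurevich, *On a local conjecture of Jacquet, ladder representations and standard modules*, Math. Z. 281 (2015).

[J] C. Jantzen, *Jacquet modules of p-adic general linear groups*, Represent. Theory 11 (2007).

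[JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compositio Math. 102 (1996).

[Ka] A. Kable, *Asai L-functions and Jacquet's conjecture*, Amer. J. Math. 126 (2004).

[KL] D. Kazhdan, G. Lusztig, *Representations of Coxeter groups and Hecke algebras*, Invent. Math. 53 (1979).

[LM] E. Lapid, A. Mínguez, *Geometric conditions for □-irreducibility of certain representations of the general linear group over a non-archimedean local field*, Adv. Math. 339 (2018).

[M1] N. Matringe, *Conjectures about distinction and local Asai L-functions*, IMRN (2009).

[M2] N. Matringe, *Distinguished generic representations of GL(n) over p-adic fields*, IMRN (2011).

[M3] N. Matringe, *Linear and Shalika local periods for the mirabolic group, and some consequences*, arXiv:1210.4307.

[M4] N. Matringe, *Unitary representations of GL(n,K) distinguished by a Galois involution for a p-adic field K*, Pacific J. Math. 271 (2014).

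[M5] N. Matringe, *On the local Bump–Friedberg L-function*, J. reine angew. Math. 709 (2015).

[M6] N. Matringe, *Shalika periods and parabolic induction for GL(n) over a non archimedean local field*, Bull. London Math. Soc. 49 (2017).

[Mi] A. Mínguez, *Sur l'irréductibilité d'une induite parabolique*, J. reine angew. Math. 629 (2009).

[O] O. Offen, *On parabolic induction associated with a p-adic symmetric space*, J. Number Theory 170 (2017).

[T] M. Tadić, *Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)*, Ann. Sci. ENS 19 (1986).

[V] C. G. Venketasubramanian, *On representations of GL(n) distinguished by GL(n−1) over a p-adic field*, Israel J. Math. 194 (2013).

[Y] C. Yang, *Linear periods for unitary representations*, arXiv:2007.11763.

[Z] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. ENS 13 (1980).
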